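# Erpenbeck's criterion is necessary and sufficient for nonlinear stability of ZND detonations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an overdriven ZND detonation of the one-dimensional reactive Euler equations satisfies a global nonlinear stability estimate in BV if and only if it is spectrally stable in the sense of Erpenbeck. In that case it is also asymptotically orbitally stable. Heat release, activation energy and shock strength need not be small. We also prove instability at large activation energy whenever the burnt gas is hotter than the gas just behind the shock.

## 1. Introduction

In the Lagrangian coordinate $y$, the reactive Euler equations are
$$U_t+F(U)_y=G(U),\qquad U=(\tau,u,E,z),\quad F=(-u,p,pu,0),\quad G=\phi(T)z\,(0,0,q,-1).\tag{1.1}$$
Here $e=E-u^2/2$, $p=(\gamma-1)e/\tau$, $T=e/c_v$, $\gamma>1$ and $q\ge0$. The sound speed is $c=\sqrt{\gamma p/\tau}$.

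A *ZND detonation* is a traveling wave $\bar U(x)$, $x=y-\bar st$. It equals a state $U_+$ with $z=1$ for $x>0$, jumps across a gas-dynamical shock to $U_N=\bar U(0^-)$, and tends smoothly to a state $U_b$ with $z=0$ as $x\to-\infty$. We assume it is *overdriven*:
$$c(U_+)<\bar s<\inf_{x<0}c(\bar U(x)).$$
The rate $\phi\ge0$ is smooth, vanishes near $T_+$ (the usual ignition cutoff), and satisfies $\phi_0:=\inf_{x<0}\phi(\bar T(x))>0$.

The wave is *spectrally stable* if Erpenbeck's stability function $D(\lambda)$ [E], recalled in §3, has no zero in $\operatorname{Re}\lambda\ge0$ except a simple one at $0$.

### Previous results

Zumbrun [Z1] proved spectral stability for small heat release and for high overdrive. Instability at large activation energy is known from computations [LS] and formal asymptotics [BL, BN]. I know of no earlier proof.

For viscous detonations, spectral stability implies nonlinear stability (Texier–Zumbrun [TZ]). For (1.1), the survey [Z2] records that "there is no corresponding nonlinear stability or bifurcation theory". Blochas and Wheeler [BW] proved nonlinear stability for Majda's simplified model. They also showed that small smooth perturbations of ZND waves can form singularities, so a theory for (1.1) must allow new shocks.

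Global solutions of (1.1) are known when the reaction rate is bounded below everywhere [CW], and for piston problems close to a nonreacting shock [La, KZ, HK, ZY]. These results do not relate the nonlinear dynamics to $D$.

### New results

Fix $0<\kappa\le\phi_0/(3\bar s)$. For $w:\mathbb R\to\mathbb R^4$, let $\|w\|$ be the supremum plus the total variation of
$$(w_1,\ w_2,\ w_3,\ e^{\kappa\max(-x,0)}w_4).$$
Call $U_0$ *admissible* if $0\le z_0\le1$ and this vector, for $w=U_0-\bar U$, tends to $0$ at $\pm\infty$. Only the reactant behind the shock carries a weight.

We write solutions in the frame $x=y-X(t)$ of the leading shock, with $X(0)=0$ and $s=X'$.

**Theorem 1.** *The following are equivalent.*

(a) *$\bar U$ is spectrally stable.*

(b) *There are $\varepsilon_*,C>0$ such that every admissible $U_0$ with $\varepsilon_0:=\|U_0-\bar U\|\le\varepsilon_*$ has a global entropy solution satisfying*
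$$\sup_{t\ge0}\|U(t)-\bar U\|+\sup_{t\ge0}|s(t)-\bar s|+\operatorname{TV}_{[0,\infty)}s\le C\varepsilon_0.\tag{1.2}$$

*When (a) holds, the solution constructed below also satisfies $s(t)\to\bar s$. Moreover $U(t)-\bar U\to0$ uniformly and in total variation on $(-L,\infty)$, for every $L$.*

Combining this with the main theorem of [Z1] gives an unconditional result.

**Corollary 2.** *Arrhenius detonations are nonlinearly asymptotically orbitally stable for sufficiently small heat release. The same holds for sufficiently high overdrive at fixed heat release and activation energy.*

**Theorem 3.** *Fix $\gamma,q,U_+,\bar s$ with $T_b>T_N$, and let $\phi=k_0e^{-\mathcal E/T}$ in the reaction zone. For all large $\mathcal E$, the function $D$ has at least two positive real zeros. In particular, (b) fails.*

Section 8 gives the asymptotics of one of these zeros. It also shows that $T_b>T_N$ whenever $q>0$, $\gamma<2$ and
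$$\bar s^2/c(U_+)^2\ge\frac{2\gamma-1}{\gamma(2-\gamma)}.\tag{1.3}$$
For $\gamma=1.4$ this covers all Mach numbers above $1.47$.

We do not prove uniqueness of the entropy solution or convergence of the phase $X(t)-\bar st$. The sonic Chapman–Jouguet case is excluded.

### Method

We pair a linear estimate that loses a derivative with a nonlinear estimate that recovers it. This strategy is familiar in Sobolev spaces; see for example [YZ]. Here it must be carried out in BV.

The obstacle is that the reaction zone reflects outgoing waves back to the shock with coefficients that need not be small. A Glimm functional cannot see the cancellation among these reflections. We therefore subtract a nonlocal corrector that removes the reflection to leading order, and apply a fractional-step Glimm scheme [G, DH] to the corrected unknown. The corrector is a physical-space counterpart of the high-frequency diagonalization in [Z1].

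## 2. Coordinates near the wave

Put $F_s(U)=F(U)-sU$. In the shock frame,
$$U_t+F_s(U)_x=G(U).\tag{2.1}$$
Along the detonation with speed $s$ and upstream state $U_+$, the compression $m=\tau_+-\tau$ satisfies
$$u=u_++sm,\qquad p=p_++s^2m,\qquad \frac{\gamma+1}2m^2-\Big(\tau_+-\frac{\gamma p_+}{s^2}\Big)m+\frac{(\gamma-1)q(1-z)}{s^2}=0.\tag{2.2}$$
The condition $c>s$ says that $m$ is the larger root and is simple. Hence $\partial_sm>0$ at fixed $z$. The left eigenvector $l=dp+c\,du$ of the forward acoustic family therefore satisfies
$$l\cdot\partial_sU>0\qquad\text{at each fixed }z\in[0,1].\tag{2.3}$$

For $x\le0$ set
$$\theta=\kappa/4,\qquad \rho(x)=e^{\theta x},\qquad R(x)=\operatorname{diag}(R_g(x),\rho^4).$$
The columns of $R_g$ are the gas-dynamical right eigenvectors at $\bar U(x)$ for the eigenvalues $-c,0,c$. The acoustic ones point in the rarefaction direction, so the third row of $R^{-1}$ is a positive multiple of $l$. We have
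$$a(x):=R^{-1}DF_{\bar s}(\bar U)R=\operatorname{diag}(-c-\bar s,\,-\bar s,\,c-\bar s,\,-\bar s).$$
Behind the shock, only family 3 moves to the right. Ahead of it, all families move to the left.

Let $\mathcal W(s,U^+)$ be the state behind the shock with speed $s$ and upstream state $U^+$. Put $\beta=R(0)^{-1}\partial_s\mathcal W(\bar s,U_+)$. By (2.3), $\beta_3>0$. The implicit function theorem then solves Riemann problems near $(U_N,U_+)$ by small waves of families $1,2,4$ followed by a large 3-shock, with Lipschitz dependence on the data.

For $\pi=(\varsigma,W')$ near $\bar\pi=(\bar s,U_N)$, define $P(x;\pi)$ on $x\le0$ by
$$F_\varsigma(P)_x=G(P),\qquad P(0)=W'.$$
The three first integrals of this equation give the gas variables as smooth functions of $(z,\pi)$, and $z'=\phi z/\varsigma$. Thus $P_x$, $P_4$, $R_g'$ and their derivatives in $x$ and $\pi$ are $O(\rho^8)$.

Let $W(t)$ be the state just behind the shock and put $\Pi=(s,W)$. Define $\pi(t)$ and $v$ by
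$$\dot\pi=\Pi-\pi,\qquad\pi(0)=\bar\pi,\qquad U=P(x;\pi)+R(x)v\quad(x<0).\tag{2.4}$$
Set
$$N=R^{-1}\big(F_s(U)-F_s(P)\big),\qquad \mathcal A=\partial_vN,$$
$$B=R^{-1}\big(G(U)-DF_s(U)(P_x+R'v)-\partial_\pi P\,\dot\pi\big).$$
These are functions of $(x,v,\pi,\dot\pi)$, since $s=\varsigma+\dot\varsigma$. Equation (2.1) becomes
$$v_t+(N)_x=B^1:=B+\partial_xN,\tag{2.5}$$
where $\partial_xN$ is taken at fixed $v$. For smooth solutions this reads $v_t+\mathcal Av_x=B$.

The definitions give
$$B=-\mu v_4e_4+B^0,\qquad \mu=\phi(T)-\kappa s\ge\phi_0/2.\tag{2.6}$$
The functions $B^0$ and $\partial_xN$ vanish when $v=0$ and $\dot\pi=0$. They and their derivatives are $O(\rho^4)$. The matrix $\mathcal A$ has the same block structure as $R$, and equals $a$ at the background.

The linearization of $B$ at the background is $bv+r\dot\varsigma-\Gamma\dot\pi$, where
$$r=R^{-1}\bar U',\qquad\Gamma=R^{-1}\partial_\pi P(x;\bar\pi),\qquad b=-\bar\mu e_4e_4^T+b^0,\qquad b^0,\,r=O(\rho^4).$$

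## 3. Linear theory

The linearization of (2.1), with speed perturbation $\vartheta$ and forcing terms $f,g$, is
$$w_t+aw_x=bw+r\vartheta(t)+f\quad(x<0),\qquad w(0,t)=\beta\vartheta(t)+g(t).\tag{3.1}$$
Differentiating the family $P$ gives steady solutions:
$$a\Gamma'(\pi-\bar\pi)=b\Gamma(\pi-\bar\pi)+r(\varsigma-\bar s).\tag{3.2}$$

Let $\bar t(x)=\int_x^0a_3^{-1}$. We solve the adjoint equation $(\psi a)'=\psi(\lambda-b)$ for a row vector $\psi$ by setting $\psi a=e^{-\lambda\bar t}\Psi$ and
$$\Psi_i(x)=\delta_{i3}-\int_{-\infty}^xe^{-\lambda t_i(y,x)}n_i(y,x)\,(\Psi a^{-1}b^0)_i(y)\,dy.\tag{3.3}$$
Here $t_i(y,x)=\int_y^x(a_3^{-1}-a_i^{-1})\ge0$. Also $n_4=\exp(-\int_y^x\bar\mu/\bar s)$, and $n_i=1$ for $i\ne4$. Define
$$d(\lambda)=\Psi(0,\lambda)\beta-\int_{-\infty}^0\psi r\,dx.$$

Let $\mathfrak M$ be the Banach algebra of Laplace transforms of finite measures on $[0,\infty)$, normed by total variation.

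**Lemma 4.** *Equation (3.3) has a solution with $\Psi(x)=e_3^T+O(\rho^4)$ in $\mathfrak M$. The function $d$ is a positive constant plus the Laplace transform of an $L^1(0,\infty)$ function.*

*Proof.* The factor $e^{-\lambda t_i}n_i$ has norm at most one in $\mathfrak M$. The $n$th term of the Neumann series therefore has norm at most $(C\rho^4)^n/n!$. This proves the first assertion.

Expand each term into its scalar summands. Each summand is the image of an integrable density on $\{y_n<\dots<y_1<x\}$ under the total delay $\sum_k t_{i_k}(y_k,y_{k-1})$, where $y_0=x$. Suppose some $i_k\ne3$, and take the largest such $k$. The delay has nonzero derivative in $y_k$, so the image measure is absolutely continuous.

The remaining summands contribute the constant $\exp(-\int_{-\infty}^0b_{33}/a_3)\,e_3^T$ to $\Psi(0)$. The term $\int\psi r$ is absolutely continuous, because $\bar t'\ne0$. Since $\beta_3>0$, the second assertion follows. ∎

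If $\lambda w+aw'=bw+r\vartheta+f$, then
$$(\psi aw)'=\psi(r\vartheta+f).\tag{3.4}$$
For $\operatorname{Re}\lambda>0$, $\psi$ is the decaying adjoint solution. Up to a nonvanishing factor, Erpenbeck's function is therefore [Z1, §5]
$$D=\psi(0)R(0)^{-1}\big(\lambda(U_+-U_N)+G(U_N)\big).$$
At $x=0$ we have $U_+-U_N=-Ra\beta$ and $G(U_N)=Rar$. Translation invariance gives $ar'=br$, so $(\psi ar)'=\lambda\psi r$. It follows that $D=-\lambda d$. Hence **spectral stability means that $d\ne0$ on $\operatorname{Re}\lambda\ge0$.**

For real $\lambda\ge0$, let $w$ solve $\lambda w+aw'=bw+r$ with $w(0)=\beta$. The equation for $e^{-\lambda\bar t}w$ has nonnegative diagonal coefficients plus integrable terms. This function is therefore bounded as $x\to-\infty$, and (3.4) gives
$$d(\lambda)=\lim_{x\to-\infty}e^{-\lambda\bar t(x)}w_3(x).\tag{3.5}$$
At $\lambda=0$, $Rw$ is the derivative of the profile with respect to $s$. Thus (2.3) shows that, for every overdriven wave,
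$$d(0)>0.\tag{3.6}$$

**Lemma 5.** *Assume spectral stability. Let $w,\vartheta,g$ be bounded, vanish for $t<0$, and solve (3.1) for $t<t_*$. Suppose $w$ is BV on bounded sets and $f$ is a measure. Then, with all integrals over $t<t_*$ and $C$ independent of $t_*$,*
$$\int|\vartheta|+\iint\rho|w|\le C\Big(\int|g|+\iint(|f_3|+\rho|f|)\Big).$$

*Proof.* Continue the solution past $t_*$ with $f=g=0$ and $\vartheta=w_3(0,t)/\beta_3$. Iteration along characteristics gives a continuation that grows at most exponentially in $L^\infty$. For large $\operatorname{Re}\lambda$, the Laplace transform and (3.4) give
$$d\,\hat\vartheta=\int\psi\hat f-\Psi(0)\hat g.$$
The Paley–Wiener theorem [GLS, Ch. 2] says that a nonzero constant plus the Laplace transform of an $L^1$ function is invertible in $\mathfrak M$ if it has no zero in $\operatorname{Re}\lambda\ge0$. Together with Lemma 4, this bounds $\|\vartheta\|_{L^1(0,\infty)}$ as required.

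Now integrate (3.1) along characteristics from $x=0$, with $-x$ as the evolution variable. This is possible because no $a_i$ vanishes. The term $-\bar\mu w_4$ damps in this direction, and $b^0$ and $r$ are integrable. Gronwall's inequality, applied on domains of determinacy that exhaust the quarter plane, gives
$$\|w(x,\cdot)\|_{L^1(0,\infty)}\le C\big(\|\vartheta\|_{L^1}+\|g\|_{L^1}+|f|([x,0)\times[0,t_*))\big).$$
Multiply by $\rho(x)$ and integrate. ∎

## 4. A corrected Glimm scheme

### The corrector

Define
$$k_3=0,\qquad k_i=\frac{b_{3i}}{a_i-a_3}\quad(i\ne3),\qquad Z(x)=k(x)\cdot\int_x^0V,\qquad v=V+Ze_3.\tag{4.1}$$
The vector $k$ and its derivatives are $O(\rho^4)$. Since $k_3=0$, the functions $v$ and $V$ determine each other.

Put $N_*=R(0)^{-1}(F_s(W)-F_s(P(0)))=O(|\dot\pi|)$, and define
$$\dot Z:=k\cdot\Big(N-N_*+\int_x^0B^1\Big),\qquad S:=B-\mathcal Ae_3Z_x-\dot Ze_3.\tag{4.2}$$
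For smooth solutions, (2.5) gives $Z_t=\dot Z$ and $V_t+\mathcal AV_x=S$. In the scheme, (4.2) is simply a definition.

### The scheme

Choose $0<a_*<a^*$ so that all small waves near the profile, on either side of the shock, have shock-frame speeds of modulus in $(a_*,a^*)$. Put $x_j=jh$, $\rho_j=\rho(x_j)$ and $\Delta t=h/(2a^*)$.

A configuration consists of a parameter $\pi$, a function $V$ on $x<0$, and a function $U$ on $x>0$. Both functions are constant on the cells $(x_j,x_{j+1})$, and we write $V_j$ for the cell values. On $x<0$, define $U$ by (2.4) and (4.1).

At each node, solve the homogeneous Riemann problem with data $U(x_j\pm)$. The large shock at node $0$ defines $\Pi=(s,W)$, and we set $\dot\pi=\Pi-\pi$. Let $\sigma_j=(\sigma_{i,j})_{i=1}^4$ be the strengths of the small waves, so that $\sigma_{3,0}=0$. For $j<0$ we measure the 4-wave by the jump of $V_4$.

Initially $\pi=\bar\pi$, and we take midpoint values of the data. Each time step has two parts.

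1. **Source.** Replace $\pi$ by $\pi+\Delta t\,\dot\pi$. Replace $V_j$ by $V_j+\Delta t\,S_j$, where $S_j$ is the midpoint value of $S$. From now on, hats denote the resulting configuration.
2. **Sampling.** Choose $\xi$ uniformly in $(-a^*,a^*)$, independently of the past. For each cell, take the Riemann fan at its left node if $\xi>0$ and at its right node if $\xi<0$. Evaluate that fan at speed $\hat s+\xi$. On $x>0$ this is the new cell value. On $x<0$, convert it to a value of $V$ by inverting $V\mapsto\hat P+R(V+\hat Ze_3)$ at that node. Then recompute $Z$.

Sampling moves some of the waves by one node, and may split a rarefaction. If $0<\xi<a_*$, all 3-waves behind the shock move right. If $-a_*<\xi<0$, all other small waves move left. A wave that moves to node $0$ is called *absorbed*.

We use two standard facts [G, Br]. Wave strengths are $C^{2,1}$ functions of the Riemann data. When two adjacent fans are merged, their strengths add up to an error bounded by a constant times their *interaction amount*, the sum of products of the sizes of approaching waves. Family 4 decouples from the homogeneous gas dynamics and adds exactly.

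On $x>0$ this is the ordinary Glimm scheme with outflow. The strength present there, plus all the strength absorbed from that side, is at most $C\varepsilon_0$.

### One step

Put
$$\ell=|\dot\pi|+\int_{-\infty}^0\rho|V|,\qquad \mathcal D=\ell+\sum_{j\le0}\big(\rho_j|\sigma_j|+|\sigma_{4,j}|\big).$$
Both parts of a step preserve $V_4(-\infty)=0$. Hence
$$\|V_4\|_\infty\le\mathcal D,\qquad |V(0^-)|\le C(|\sigma_0|+|\dot\pi|).\tag{4.3}$$

**Lemma 6.** *Suppose $\sum|\sigma_j|$, $\|V\|_\infty$, $|\pi-\bar\pi|$ and $|\dot\pi|$ are $O(\varepsilon)$, with $\varepsilon$ small. For $j<0$ set*
$$\delta_j=h\rho_j^3(|V_{j-1}|+|V_j|+\ell)+(\varepsilon\rho_j^3+|\dot\pi|+\|V_4\|_\infty)|\sigma_j|.$$

(i) *In the source part, for $j<0$ and some $\mu_j\ge\phi_0/2$,*
$$|\hat\sigma_{3,j}-\sigma_{3,j}|\le C\Delta t\,(\rho_j^3|\sigma_{3,j}|+\delta_j),\tag{4.4}$$
$$|\hat\sigma_{i,j}-(1-\mathbf 1_{i=4}\,\mu_j\Delta t)\sigma_{i,j}|\le C\Delta t\,(\rho_j^3|\sigma_j|+\delta_j)\qquad(i\ne3).\tag{4.5}$$
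*At the shock, $|\hat\sigma_0-\sigma_0|+|\hat\Pi-\Pi|\le C\Delta t(|\sigma_0|+\ell)$.*

(ii) *After sampling, the strengths at a node $j<0$ are the sums of those that stay or arrive there, up to an error*
$$O\Big(I_j+\varepsilon h\rho_j^3\sum_{|j'-j|\le1}|\hat\sigma_{j'}|\Big),$$
*where $I_j$ is their interaction amount. At node $0$, the new strengths are those of the waves that stay, and $\Pi$ is unchanged, up to errors bounded by a constant times the absorbed strength.*

The essential point is that the first term on the right of (4.4) involves only family 3.

*Proof.* For $j<0$ write $\sigma_j=\mathcal M[V]_j$, where
$$\mathcal M=\operatorname{diag}\big(\mathcal L(U^-,U^+)R_g(x_j),\,1\big).$$
Here $\mathcal L$ is the derivative of the gas-wave strengths with respect to the right state, averaged along the segment from $U^-$ to $U^+$. It is $C^{1,1}$, and $\mathcal L(\bar U,\bar U)R_g\equiv I$. Hence $\mathcal M=I+O(\varepsilon)$.

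Now vary $x$ with $V^\pm$ fixed. The gas part of $U^\pm_x$ is that of $\bar U'$ plus $O(\varepsilon\rho^3)$. Subtracting the derivative of $\mathcal L(\bar U,\bar U)R_g=I$ gives
$$|\partial_x\mathcal M|\le C\varepsilon\rho^3.\tag{4.6}$$

(i) We have $\int_x^0(|V|+|B^1|)\le C\rho^{-1}\ell$. So, inside cells,
$$|Z|+|Z_x|+|Z_{xx}|+|(S_1,S_2,S_3)|+|S_x|\le C\rho^3(|V|+\ell).\tag{4.7}$$
At a node, $Z$ and the integrals in (4.2) are continuous, and $[Z_x]=-k\cdot[V]$. Therefore, by (4.1),
$$[S_3]=\sum_i\big(b_{3i}+(a_3-a_i)k_i\big)[V_i]+O(\varepsilon\rho_j^3|\sigma_j|)=b_{33}\sigma_{3,j}+O(\varepsilon\rho_j^3|\sigma_j|).$$
The jumps $[S_1]$ and $[S_2]$ are $O(\rho_j^3|\sigma_j|)$. By (2.6),
$$[S_4]=-\mu_j\sigma_{4,j}+O\big((\rho_j^3+\|V_4\|_\infty)|\sigma_j|\big).$$
By (4.7), the difference of adjacent midpoint values of $S$ is $[S]+O(\delta_j)$.

The source part changes the gas states at $x_j$, and hence $\mathcal M$, by $O(\Delta t(|\dot\pi|+\varepsilon\rho_j^3))$. Since $\mathcal M$ is block diagonal, (4.4) and (4.5) follow. The estimate at the shock follows from $Z(0)=0$, (4.3) and Lipschitz dependence of the Riemann solution.

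(ii) The new jump of $V$ at $x_j$ is the concatenation of two partial fans. One of them is imported from a neighboring node, which by (4.6) changes its strengths by a relative amount $O(\varepsilon h\rho_j^3)$. Recomputing $Z$ has the same effect, because sampling changes $V$ by $O(\varepsilon h)$ in $L^1$. Now apply Glimm's interaction estimate.

At node $0$, replacing the left state by a state inside the fan only deletes the departing waves. Every other change of the Riemann data is bounded by a constant times the absorbed strength. ∎

By (4.3), for every $L\ge0$,
$$\sum_{j<0,\ x_j\le-L}\delta_j\le C\big(e^{-\theta L}\ell+\varepsilon\mathcal D\big).\tag{4.8}$$

### Consistency

Let $(\eta,\zeta)$ be either $\pm$ a component of $(U,F(U))$, or minus the specific entropy with flux $\zeta=0$. Let $\mathbb E$ denote expectation over the current $\xi$.

**Lemma 7.** *Under the hypotheses of Lemma 6, for $0\le\varphi\in C_c^2(\mathbb R)$,*
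$$\mathbb E\int\varphi\,\big(\eta(U^{\rm new})-\eta(U)\big)\le\Delta t\int\big(\varphi_x(\zeta-s\eta)+\varphi\,D\eta\,G\big)(U)+O(h^2).$$

*Proof.* On $x<0$ write $U^{\rm new}-U=R(V^{\rm new}-\hat V)+J$, where
$$J=\hat P-P+\Delta t\,RS_j+Re_3(Z^{\rm new}-Z)=O(h).$$
On $x>0$ put $J=0$.

We first compute $\mathbb EZ^{\rm new}$. By conservation in a Riemann fan, node $j<0$ contributes $-\Delta t[\hat N]_j$ to the expected change of $\int V$ under sampling. Node $0$ contributes $-\Delta t(\hat N_*-\hat N(0^-))$. By Lemma 6(i), removing the hats costs $O(h^2)$ in total.

For $i\ne3$ we have $S_i=B^1_i-(N_i)_x$ inside cells. Adding the node and cell contributions gives, for $x\in(x_j,x_{j+1})$ and locally uniformly in $x$,
$$\mathbb E\int_x^0(V_i^{\rm new}-V_i)=\Delta t\Big(N-N_*+\int_x^0B^1\Big)_i+O\big(h^2+h|\hat\sigma_j|+h|\hat\sigma_{j+1}|\big).$$
Thus $\mathbb E(Z^{\rm new}-Z)=\Delta t\,\dot Z+O(h^2)$ in $L^1_{\rm loc}$. The definitions of $S$ and $B$ now give
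$$\mathbb EJ=\Delta t\,\big(G(U)-DF_s(U)U_x^{\rm ac}\big)+O(h^2)\quad\text{in }L^1_{\rm loc},\tag{4.9}$$
where $U_x^{\rm ac}$ is the derivative inside cells. This holds trivially on $x>0$.

The sampling increment is $O(h)$ in $L^1$. So, up to $O(h^2)$, the change of $\int\varphi\eta$ is $\int\varphi D\eta(U)J$ plus the change caused by sampling with $\hat P$ and $\hat Z$ frozen. By the entropy inequality in each fan, including the one at $0$, the expectation of the latter is at most
$$-\Delta t\sum_j\varphi(x_j)\,[\zeta-s\eta]_j+O(h^2).$$
Adding (4.9) and integrating by parts proves the lemma. ∎

## 5. Total variation estimates

Fix a horizon $t_*$, and a small $\varepsilon>\varepsilon_0$ to be chosen later. Constants $C$ do not depend on $t_*,\varepsilon,\varepsilon_0,h$ or $L$.

Write $\langle\cdot\rangle$ for $\Delta t$ times the sum over the steps performed. Let $A$ be the total strength absorbed from behind the shock, and $I$ the sum of all the $I_j$. Put
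$$M=\varepsilon_0+\langle\mathcal D\rangle+A+I,\qquad\Lambda=\langle\ell\rangle.$$
Run the scheme until time $t_*$, or until $M$ first exceeds $\varepsilon$.

Call the absolute errors in wave strength estimated in Lemma 6 *creation*. Let $c_{i,j}$ be the total creation in family $i$ at node $j\le0$. By Lemma 6 and (4.8), the total creation and the variation of $\Pi$ in time are at most $CM$. By (4.3), so are $\sum|\sigma_j|$, $\|V\|_\infty$, $|\pi-\bar\pi|$ and $|\dot\pi|$. Inductively, Lemma 6 applies at every step, and $M\le C\varepsilon$ even after the last one.

**Random errors.** We replace certain increments of size $O(h)$ by their conditional expectations. Over $O(1/h)$ steps, the difference is a stopped martingale of variance $O(h)$. Along $h=2^{-n}$ it tends to zero almost surely, uniformly on bounded time intervals, by Doob's inequality and Borel–Cantelli. We need only countably many weights and test functions. Fix a realization for which all the corresponding errors are $o(1)$ as $h\to0$.

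**Proposition 8.** *For small $\varepsilon$, every bounded interval $\mathcal J$ with distinct rational endpoints, and every integer $L\ge2$,*
$$M\le C(\varepsilon_0+\Lambda)+o(1),\tag{5.1}$$
$$\Big\langle\sum_{x_j\in\mathcal J}|\sigma_j|\Big\rangle\le C|\mathcal J|M+o(1),\tag{5.2}$$
$$\Big\langle\sum_{-L-1\le x_j\le-L}|\sigma_{3,j}|\Big\rangle\le C\big(\varepsilon_0+(\varepsilon+e^{-\theta L})M\big)+o(1).\tag{5.3}$$

*Proof.* Let $Q$ be Glimm's potential of approaching small gas waves at the nodes $j\le0$. Moving the waves and adding their strengths decreases $Q$ by at least $\sum_jI_j$. Deleting absorbed waves does not increase it. Creation increases it by at most $C\varepsilon$ times the amount created. Since $Q\le C\varepsilon_0^2$ initially,
$$I\le C\varepsilon M.\tag{5.4}$$

Let $\omega\ge0$ be a bounded Lipschitz weight that is nonincreasing in the direction of motion of family $i$. Let $\omega_j^\#$ be the absolute value of its difference quotient from $x_j$ in that direction. Moving waves never increases $\sum\omega_j|\sigma_{i,j}|$. With probability $a_*\Delta t/h$, all $i$-waves move. Summing over the steps gives
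$$a_*\Big\langle\sum_j\omega^\#_j|\sigma_{i,j}|\Big\rangle+\mathbf 1_{i=3}\,\omega(0)A+\mathbf 1_{i=4}\frac{\phi_0}2\Big\langle\sum_{j<0}\omega_j|\sigma_{4,j}|\Big\rangle\le\sum_j\omega_j\big(|\sigma^{\rm init}_{i,j}|+c_{i,j}\big)+o(1).\tag{5.5}$$

First take $i=3$ and $\omega=e^{-K\rho}$. For small $h$ we have $\omega^\#_j\ge\frac12K\theta\rho_j\omega_j$. A large fixed $K$ therefore absorbs the first term of (4.4). Using (4.8) and (5.4) for the other terms,
$$\Big\langle\sum_{j<0}\rho_j|\sigma_{3,j}|\Big\rangle+A\le C(\varepsilon_0+\Lambda+\varepsilon M)+o(1).\tag{5.6}$$

Next sum (5.5) over $i=1,2,4$ with $\omega=e^{K\rho}$. A large fixed $K$ absorbs the terms $\rho_j^3|\sigma_{i,j}|$ with $i\neq3$, as well as the source contribution $|\sigma_0|$ at the shock. Creation by 3-waves is bounded by (5.6), and creation by upstream waves is at most $C\varepsilon_0$. Thus the remaining part of $\langle\mathcal D\rangle$ is also bounded by the right side of (5.6). Absorbing $C\varepsilon M$ proves (5.1).

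For (5.2), take $\omega$ with infimum zero, with slope $\pm1$ on the concentric triple of $\mathcal J$, and constant elsewhere. The same argument applies ahead of the shock.

For (5.3), this weight vanishes on $x\ge-L+1$. By (4.4), (4.8) and (5.4), the creation of 3-waves to the left of that point is at most $C(\varepsilon+e^{-\theta L})M$. ∎

## 6. Proof that (a) implies (b)

### Passage to the limit

Choose a subsequence along which $M$ tends to its upper limit, again denoted $M$, and the final times converge. All time integrals in this section run up to the limiting final time.

The approximations are bounded in $L^\infty_tBV_x$ and change by $O(h)$ in $L^1_{\rm loc}$ per step. The functions $\Pi$ and $U(0^+,\cdot)$ have bounded variation in time. By Helly's theorem a further subsequence converges. By Lemma 7 the limit is an entropy solution of (2.1) with data $U_0$.

Applying (5.2) to short intervals around $0$ shows that the traces of the limit are the limits of $W$ and of the upstream boundary values. Thus (2.4) and (2.5) hold, and
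$$W=\mathcal W(s,U(0^+,t)),\qquad \operatorname{TV}_tU(0^+,\cdot)\le C\varepsilon_0,\qquad \operatorname{TV}s+\int|\dot\pi|\le CM.$$
By dominated convergence, (5.1) gives
$$M\le C\Big(\varepsilon_0+\int|\dot\pi|+\iint\rho|v|\Big).\tag{6.1}$$

Lower semicontinuity carries (5.2) and (5.3) over to $V_x$. Since $|V(0^-)|\le C|\dot\pi|$, we get $\int|V(x,t)|\,dt\le C(1+|x|)M$. Then $\int|Z_x|\,dt\le C\rho^2M$ by (4.7). Consequently, for intervals $\mathcal J\subset(-\infty,0)$,
$$\iint_{x\in\mathcal J}|v_x|\le C|\mathcal J|M,\qquad\int|v(x,t)|\,dt\le C(1+|x|)M,\tag{6.2}$$
$$\iint_{-L-1<x<-L}|\partial_xv_3|\le C\big(\varepsilon_0+(\varepsilon+e^{-\theta L})M\big).\tag{6.3}$$

### The lower-order terms

Let $\mathcal R$ denote any quantity bounded by
$$C_L(\varepsilon_0+\varepsilon M)+C(1+L)e^{-\theta L}M,$$
where $C_L$ may depend on $L$. We show that both integrals in (6.1) are $\mathcal R$.

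Put $\tilde v=v+\Gamma(\pi-\bar\pi)$. Taylor expansion of (2.5), followed by (3.2), gives
$$\tilde v_t=-av_x+bv+r\dot\varsigma+f=-a\tilde v_x+b\tilde v+r(s-\bar s)+f.\tag{6.4}$$
Here $|f|\le C\varepsilon(|v_x|+|v|+|\dot\pi|)$ as measures. By (6.2), the mass of $f$ on $x>-L-1$ is at most $C_L\varepsilon M$.

At the boundary,
$$\tilde v(0,t)=R(0)^{-1}(W-U_N)=\beta(s-\bar s)+g,\qquad |g(0^+)|+\operatorname{TV}g\le C(\varepsilon_0+\varepsilon M).$$

Extend $\tilde v$, $s-\bar s$ and $g$ by zero to $t<0$. In the second form of (6.4), this replaces $f$ by $f_0=f+v(\cdot,0)\delta_{t=0}$. Let $\mathcal K$ be convolution in time with $e^{-t}\mathbf 1_{t>0}$, and put $H=1-\mathcal K=\mathcal K\partial_t$. By (2.4),
$$\pi-\bar\pi=\mathcal K(\Pi-\bar\pi),\qquad\dot\pi=H(\Pi-\bar\pi).$$

Let $\chi$ be a smooth cutoff that equals $1$ on $[-L,0]$ and $0$ on $x\le-L-1$, with $|\chi'|\le2$. Then $w=\chi H\tilde v$ and $\vartheta=H(s-\bar s)$ solve (3.1). The boundary forcing is $Hg$ and the interior forcing is
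$$\chi Hf_0+a\chi'H\tilde v-(1-\chi)r\vartheta.$$
In the norms of Lemma 5, the terms $Hg$, $\chi Hf_0$ and $(1-\chi)r\vartheta$ are $\mathcal R$.

For the middle term, use $H=\mathcal K\partial_t$ and the first form of (6.4) on the strip $-L-1<x<-L$. By (6.2), its mass is at most $C(1+L)M$, which is $\mathcal R$ after multiplication by $\rho$. Its third component is $\mathcal R$ without the weight, by (6.3) and because $r$ and the third row of $b$ are $O(\rho^4)$.

Since $|\dot\pi|\le C(|\vartheta|+|Hg|)$, Lemma 5 gives
$$\int|\dot\pi|+\iint_{x>-L}\rho|H\tilde v|\le\mathcal R.\tag{6.5}$$

Finally, write $v=H\tilde v+v^\flat$, where $v^\flat=\mathcal K\tilde v-\Gamma(\pi-\bar\pi)$. Apply $\mathcal K$ to the second form of (6.4) and subtract (3.2). This gives
$$av^\flat_x=bv^\flat-H\tilde v+\mathcal Kf_0,\qquad v^\flat(0,t)=0.$$
The propagator of this ordinary differential equation is bounded in the direction of decreasing $x$. So (6.5) implies $\iint_{x>-L}\rho|v^\flat|\le\mathcal R$. The tail $\iint_{x<-L}\rho|v|$ is $\mathcal R$ by (6.2).

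### Closing the estimate

Inequality (6.1) now reads
$$M\le C_L(\varepsilon_0+\varepsilon M)+C(1+L)e^{-\theta L}M.$$
Choose $L$ large and then $\varepsilon$ small. We obtain $M\le C_*\varepsilon_0$, with $C_*\geq1$ independent of $t_*$.

Take $\varepsilon_*=\varepsilon/(2C_*)$. Then, for every $t_*$, the scheme reaches $t_*$ when $h$ is small. A diagonal subsequence converges to a global entropy solution satisfying (1.2), and (6.2) holds on $0<t<\infty$ with $M\le C_*\varepsilon_0$. The bounds $0\le z\le1$ follow from $z_t=-\phi z$ at fixed $y$. This proves (b).

## 7. Convergence and necessity

### Convergence to a steady wave

Ahead of the shock, follow a marker that moves one node left whenever $-a_*<\xi<0$. Its limiting speed is $-a_*$. The Glimm functional of the waves to its right does not increase. Hence
$$\operatorname{TV}_{x>0}U(t)\le C\operatorname{TV}_{x>a_*t/2}U_0\to0,$$
and $U(t)\to U_+$ uniformly on $x>0$. Since $\Pi$ has bounded variation, $\Pi$ and $\pi$ both tend to a limit of the form $(s_\infty,\mathcal W(s_\infty,U_+))$. In particular $\dot\pi\to0$.

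Waves move at most one node per step. So the strength in $[-L,0]$ at time $t$ is at most the strength in $[-L-2a^*-1,0]$ at any time $t'\in[t-1,t]$, plus the creation in between. Average over $t'$ and let $h\to0$.

By (5.2) and the bound on total creation, the result is at most $C\mathfrak m([t-1,t])$. Here $\mathfrak m$ is a finite measure on $[0,\infty)$, namely a weak limit of the creation plus the strength in the larger interval. This bound tends to zero. With (4.3), it shows that $v(t)\to0$ uniformly and in variation on $(-L,0)$.

### The limiting speed

It remains to prove $s_\infty=\bar s$. Let $\delta=U_b(s_\infty)-U_b$, where $U_b(s)$ is the burnt state at speed $s$.

The functions $U(nx,nt)$ are bounded in BV. The conservation laws for $(\tau,u,E+qz)$ make them precompact in $L^1_{\rm loc}$ on $x<0$, where $z\to0$. Any limit $U^\infty$ as $n\to\infty$ is an entropy solution of the nonreacting equations in the frame of speed $s_\infty$, with initial value $U_b$. By (6.2),
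$$\int|U^\infty(x,t)-U_b-\delta|\,dt\le C|x|,$$
so its boundary trace is $U_b+\delta$. The relative entropy inequality then gives
$$\int_{-\infty}^0|U^\infty(x,t)-U_b|^2dx\le Ct|\delta|^2.$$

Let $l_b=l(U_b)$ and $a_\infty=c(U_b)-s_\infty>0$. The conserved quantity $l_b\cdot(U^\infty-U_b)$ has flux
$$a_\infty\, l_b\cdot(U^\infty-U_b)+O(|U^\infty-U_b|^2).$$
Test its conservation law with $\varphi(x-a_\infty t)$, where $\varphi\in C_c^\infty(-1,0)$ and $\int\varphi=1$. This function has compact support in the closed quarter plane. We obtain $|l_b\cdot\delta|\le C|\delta|^2$.

By (2.3), this implies $|s_\infty-\bar s|\le C|s_\infty-\bar s|^2$. After decreasing $\varepsilon_*$, we conclude that $s_\infty=\bar s$. This proves the convergence assertions.

### Proof that (b) implies (a)

Take $U_0=\bar U+\epsilon Rw_0$ with $w_0\in C_c^\infty(-\infty,0)$. By (1.2), along a sequence $\epsilon\to0$, the quotients $(U-\bar U)/\epsilon$ converge weak-$*$ in $L^\infty$. The quotients $(s-\bar s)/\epsilon$ converge to a function $\vartheta$ of bounded variation on $[0,\infty)$.

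The quadratic remainders are uniformly $O(\epsilon^2)$, so the limits solve the linearization of (2.1) on the whole line. Take Laplace transforms for $\operatorname{Re}\lambda>0$. On $x>0$ the only bounded solution is zero. The jump relation at $0$ is then the boundary condition in (3.1) with $g=0$. By (3.4),
$$d(\lambda)\int_0^\infty e^{-\lambda t}\vartheta\,dt=\int\psi(x,\lambda)w_0(x)\,dx.$$
Since $\vartheta$ has bounded variation, the integral on the left is $O(1/|\lambda|)$.

Suppose $d(\lambda_0)=0$ with $\operatorname{Re}\lambda_0\ge0$. Then $\lambda_0\ne0$ by (3.6). Letting $\lambda\to\lambda_0$ gives $\int\psi(x,\lambda_0)w_0\,dx=0$ for every $w_0$. This contradicts Lemma 4, and Theorem 1 is proved. ∎

## 8. Instability at large activation energy

The slow time scale used here comes from the formal analysis of Buckmaster and Ludford [BL].

By (2.2), $T$ is proportional to $(p_++\bar s^2m)(\tau_+-m)$, a concave quadratic in $m$. For $q>0$, therefore, $T_b>T_N$ is equivalent to $m_b+m_N>\tau_+-p_+/\bar s^2$. Also
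$$m_b>\frac{m_N}2=\frac{\tau_+-\gamma p_+/\bar s^2}{\gamma+1}.$$
These two facts give the sufficient condition (1.3).

### The profile

Assume $T_b>T_N$ and put $g(z)=1/T_N-1/T(z)$. Concavity gives $g(z)\ge g_0(1-z)$ for some $g_0>0$. Rescale $x$ and $t$ so that the induction length
$$L_{\rm ind}=\frac{\bar s\,e^{\mathcal E/T_N}}{k_0\,\mathcal E\,|g'(1)|}$$
equals one. For each $z\in(0,1)$, the point $x(z)$ where $\bar z=z$ then satisfies
$$-x(z)=\mathcal E|g'(1)|\int_z^1e^{-\mathcal Eg(z')}\frac{dz'}{z'}\longrightarrow1\qquad(\mathcal E\to\infty).$$
Thus the variation of the profile on $x<0$ concentrates at $x=-1$.

Where $\bar z\le1/2$ we have $e^{\mathcal E/C}\le\phi\le e^{C\mathcal E}$. Since $\bar z(-3/2)\le1/2$ for large $\mathcal E$, it follows that
$$\bar z+|\bar z'|\le e^{\mathcal Ex}\qquad(x\le-2).\tag{8.1}$$

### The eigenvalue equation

Let $\mathcal U=(\tau,u,E+qz)$. Let $Y$ be its flux $(-u,p,pu)-s\,\mathcal U$ minus the value of that flux at $U_+$. Then $\mathcal U_t+Y_x=0$, and $Y=0$ on the detonation of every speed $s$. Near the profile, $\mathcal U$ and $T$ are smooth functions of $(Y,z,s)$ that do not depend on $\mathcal E$.

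Consider the solution in (3.5) with $\lambda=\nu/\mathcal E$, where $\nu>0$ is fixed. Denote the perturbation of $Y$ again by $Y$, and write the perturbation of $z$ as $\mathcal E\bar z'\Xi$. Using $\bar s\bar z'=\phi\bar z$ and its derivative, the linearized equations become
$$\begin{aligned}
Y'&=-\lambda(\mathcal U_YY+\mathcal U_s)-\nu\,\bar{\mathcal U}'\,\Xi,&Y(0)&=0,\\
\Xi'&=\frac{\lambda\Xi}{\bar s}-\frac1{\bar s\mathcal E}+\frac{T_YY+T_s}{T^2},&\Xi(0)&=0.
\end{aligned}$$
The coefficient $\bar{\mathcal U}'$ is bounded in $L^1$ and the others are bounded in $L^\infty$, uniformly in $\mathcal E$. Hence $|Y|+|\Xi|\le Ce^{C|x|}$, and $\Xi$ is uniformly Lipschitz on $[-2,0]$.

On $(-1,0]$ we have $Y\to0$. Therefore
$$\Xi(-1)\to-\alpha,\qquad \alpha:=\partial_sT_N/T_N^2.$$
The Hugoniot relation $e_N-e_+=\frac12(p_N+p_+)m_N$ shows that $\alpha>0$. Integrating the equation for $Y$ across $x=-1$ gives
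$$Y(-2)\to\nu\alpha(\mathcal U_b-\mathcal U_N).$$

Put $a_b=c(U_b)-\bar s$ and $n=l_b\cdot(Y/a_b+\partial_s\mathcal U_b)$. At the burnt state $l_b\,\mathcal U_Y=l_b/a_b$. So (8.1) gives
$$n'=-\lambda n/a_b+O(e^{\mathcal Ex/2})\qquad(x\le-2).$$
Up to an error of the same order, $w_3$ is a fixed positive multiple of $n$. By (3.5), $d(\nu/\mathcal E)$ therefore has the sign of
$$\lim_{x\to-\infty}e^{\lambda x/a_b}n(x)=l_b\cdot\partial_s\mathcal U_b+\frac{\nu\alpha}{a_b}\,l_b\cdot(\mathcal U_b-\mathcal U_N)+o(1).\tag{8.2}$$

The first term is positive by (2.3). The jump relations between $\mathcal U_N$ and $\mathcal U_b$ give
$$l_b\cdot(\mathcal U_b-\mathcal U_N)=-(\tau_b-\tau_N)\Big(\frac{p_b+(\gamma-1)p_N}{\tau_b}+c(U_b)\,\bar s\Big)<0.$$
So the limit of (8.2) changes sign from positive to negative at
$$\nu_*=\frac{a_b\;l_b\cdot\partial_s\mathcal U_b}{\alpha\,|l_b\cdot(\mathcal U_b-\mathcal U_N)|}>0.$$
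In the original units, $d$ therefore has a real zero
$$\lambda=\frac{\nu_*+o(1)}{\mathcal E\,L_{\rm ind}}.$$
By Lemma 4, $d$ has a positive limit as $\lambda\to+\infty$. It thus has a second, larger positive zero. Theorem 3 is proved. ∎
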